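\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks]{hyperref}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mcL}{\mathscr{L}}
\newcommand{\mcG}{\mathscr{G}}
\newcommand{\mcH}{\mathscr{H}}
\newcommand{\mcM}{\mathscr{M}}
\newcommand{\mcV}{\mathscr{V}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

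\begin{document}

\title[Exponential sums of very large degree]{Deligne's estimates and
stratification theorems for exponential sums of very large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study exponential sums in any number of variables over a field with
$q=p^n$ elements, defined by polynomials of bounded degree in $x$ and in
finitely many conjugates $x^{p^e}$. Their degrees and Betti numbers may
be powers of $q$. For one conjugate, and for all but boundedly many $e$
modulo $n$, we prove that Deligne's estimates for exponential sums and
for smooth complete intersections hold with the Betti number replaced by
$q^{\eps}$. This follows from a transfer principle valid for any number
of conjugates.

We also prove a structure theorem with integral weights and a
stratification theorem of Katz--Laumon type. When $n$ is a large prime,
these two results require no condition on the exponents.
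\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General context}

Let $k$ be a finite field with $q=p^n$ elements, and let $\psi$ be a
non-trivial additive character of $k$. \'Etale cohomology bounds an
exponential sum over $k$ by $Cq^{w/2}$, where $w$ is the top weight of
Frobenius and $C$ is a sum of Betti numbers. The model is the following
result of Deligne~\cite[Th.\,8.4]{weil1}. Call $f\in k[x_1,\ldots,x_N]$
a \emph{Deligne polynomial} if its degree $D$ is prime to $p$ and the
partial derivatives of its leading form vanish simultaneously only at
$0$. Then
\begin{equation}\label{eq-deligne}
  \Bigl|\sum_{x\in k^N}\psi(f(x))\Bigr|\leq (D-1)^Nq^{N/2}.
\end{equation}

When no smoothness is available, the stratification theorems of Katz and
Laumon~\cite{kl} and of Fouvry and Katz~\cite{fk} control $w$ for most
members of a family. Bonolis, Kowalski and Woo~\cite{bkw} survey these
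theorems and make them uniform in the coefficients. All of this requires
the degree to be small. Indeed,~(\ref{eq-deligne}) says nothing once $D$
exceeds $\sqrt q+1$, an obstacle discussed in~\cite[\S\,1.1]{bkw}.

We remove this obstacle for polynomials whose exponents have few digits
in base $p$, such as
\[
  f(x)=P(x,x^{p^e}),
\]
where $P$ has bounded degree and $e$ is arbitrary. These are the
polynomials behind sparse cyclic codes and Boolean functions of low
algebraic degree. They also define the difference varieties over finite
fields. If such an $f$ is a Deligne polynomial, its sum is a sum of
about $p^{eN}$ or more numbers of modulus exactly $q^{N/2}$. Any
improvement of~(\ref{eq-deligne}) must come from cancellation among
them.

Two earlier results are closest to ours. In one variable, Kaufman and
Lovett~\cite{kaufman-lovett} used Weyl differencing to save a power of
$q$, with an exponent that decays exponentially with the digit sums.
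(They allow every $n$, and an additional term of degree up to
$q^{1/2-\eps}$.) In any dimension, Hils, Hrushovski, Ye and
Zou~\cite{hhyz} counted the points of difference varieties up to a
factor $p^{O(e)}$, which is meaningful when $e$ is small compared with
$n$.

\subsection{Statements}

Our first result is that the cancellation among the eigenvalues is
almost total.

\begin{theorem}[Deligne's estimates without the degree]\label{th-main}
Given $N$, $\delta$ and $\eps>0$, there exists $H$ with the following
property. Let $q=p^n$, and let $e\geq 0$ be an integer such that
$a+be\not\equiv 0\pmod n$ whenever $0<\max(|a|,|b|)\leq H$. Let $X$ and
$Y$ be blocks of $N$ variables.
\begin{enumerate}
\item Let $P\in k[X,Y]$ have degree $\leq\delta$. If $P(x,x^{p^e})$ is a
Deligne polynomial, then
\[
  \Bigl|\sum_{x\in k^N}\psi(P(x,x^{p^e}))\Bigr|\leq q^{N/2+\eps}.
\]
\item Let $P_1,\ldots,P_R\in k[X,Y]$ be bihomogeneous of degree
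$\leq\delta$. If the forms $P_b(x,x^{p^e})$ define a smooth complete
intersection $Z\subset\Pp^{N-1}$ of dimension $d=N-1-R\geq 1$, then
\[
  \bigl|\,|Z(k)|-|\Pp^d(k)|\,\bigr|\leq q^{d/2+\eps}.
\]
\end{enumerate}
\end{theorem}

For $n>H$, the condition on $e$ excludes only $O(H^3)$ classes modulo
$n$. Some such condition is needed, as the Hermitian varieties
($e=n/2$) show.

We now describe the general setting. Let $k_i$ be the extension of $k$
of degree $i$. A \emph{datum of type $(N,r,R,\delta)$}, with all four
integers positive, consists of:
\begin{itemize}
\item polynomials $P_1,\ldots,P_R,g_1,\ldots,g_R\in k[X_1,\ldots,X_r]$
of degree $\leq\delta$, where each $X_\nu$ is a block of $N$ variables;
\item a polynomial $f$ of degree $\leq\delta$ in these variables and the
$1/g_b$;
\item characters $\chi_1,\ldots,\chi_R$ of $k^\times$, possibly trivial.
\end{itemize}
Let $U\subset\Aa^{Nr}$ be defined by $P_b=0$ and $g_b\neq 0$ for all
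$b$. For $X\in U(k_i)$ put
\[
  t(X;k_i)=\psi(\Tr_{k_i/k}f(X))\prod_{b}\chi_b(\mathrm{N}_{k_i/k}\,g_b(X)),
\]
and put $t(X;k_i)=0$ outside $U$. An \emph{exponent} is a tuple
$e=(e_1,\ldots,e_r)$ of non-negative integers with $e_1=0$. We write
\[
  x^{[e]}=(x^{p^{e_1}},\ldots,x^{p^{e_r}}),\qquad
  V_e=\{x\in\Aa^N\mid x^{[e]}\in U\},\qquad
  S(e;k_i)=\sum_{x\in k_i^N}t(x^{[e]};k_i).
\]
The last sum depends only on $e$ modulo $in$.

\begin{definition}
An exponent $e$ is \emph{$H$-free} if
$b_1+b_2e_2+\cdots+b_re_r\not\equiv0\pmod n$ for all $b\in\Zz^r$ with
$0<\max|b_\nu|\leq H$. This implies $n>H$.
\end{definition}

The next theorem turns an estimate with an unspecified constant into one
with constant $q^\eps$.

\begin{theorem}[Transfer principle]\label{th-transfer}
Given a type, an integer $M_0\geq1$ and $\eps>0$, there exists $H$ with
the following property. Consider a datum of this type, an $H$-free
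exponent $e$, an integer $w\geq0$, and $Q\in\Zz[T]$ all of whose
monomials have degree $>w/2$. Suppose that
\[
  S(e';k_j)=Q(q^j)+O(q^{jw/2})\qquad(j\to\infty)
\]
for each exponent $e'\equiv e\pmod{nM_0}$ whose gaps
$e'_{\nu+1}-e'_\nu$ are all large enough. The threshold and the implied
constant may depend on anything but $j$. Then
\[
  |S(e;k)-Q(q)|\leq q^{w/2+\eps}.
\]
\end{theorem}

The remaining results hold under the weaker assumption
\begin{equation}\label{eq-hyp}
  \text{$e$ is $H$-free,\quad or\quad $n>1$ has no prime factor $\leq H$.}
\end{equation}
In each of them, $H$ is large enough in terms of the type and of $\eps$
only. The first is an analogue of the structure theorem recalled
in~\cite[Th.\,1.1]{bkw}.

\begin{theorem}[Structure theorem]\label{th-structure}
Assume~\textup{(\ref{eq-hyp})}. There exist an integer $m\geq1$ and, for
$i$ coprime to $m$, exponents $e^{(i)}\equiv e\pmod n$, with the
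following property. For every datum of the given type there is a list of
at most $q^\eps$ Weil numbers $\lambda$ of integral weights, each with a
sign, such that
\[
  S(e^{(i)};k_i)=\sum_\lambda\pm\lambda^i\qquad\text{for all $i$ coprime to $m$.}
\]
\end{theorem}

\begin{corollary}\label{cor-count}
Assume~\textup{(\ref{eq-hyp})}.
\begin{enumerate}
\item If $V_e(k)$ is not empty, there are integers $0\leq d\leq N$ and
$1\leq c\leq q^\eps$ such that
$\bigl||V_e(k)|-cq^d\bigr|\leq q^{d-1/2+\eps}$.
\item If $N=1$ and all $P_b$ are zero, then either $t(x^{[e]};k)$ is
constant on $V_e(k)$, or $|S(e;k)|\leq q^{1/2+\eps}$.
\end{enumerate}
\end{corollary}

Finally, the cascade of bounds of~\cite[Th.\,1.1]{fk} survives, with no
smoothness assumption and no excluded primes.

\begin{theorem}[Stratification]\label{th-strat}
Assume~\textup{(\ref{eq-hyp})} and $V_e(k)\neq\emptyset$, and let $d$ be
as in Corollary~\textup{\ref{cor-count}}. There exist sets
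$k^N\supset Z_1\supset\cdots\supset Z_N$ such that:
\begin{enumerate}
\item for $h\in k^N$ outside $Z_j$, we have
\[
  \Bigl|\sum_{x\in k^N}t(x^{[e]};k)\psi(h\cdot x)\Bigr|\leq q^{(d+j-1)/2+\eps};
\]
\item for all subsets $A_1,\ldots,A_N$ of $k$ with at most $T$ elements
each, we have
\[
  |Z_j\cap(A_1\times\cdots\times A_N)|\leq q^\eps T^{N-j}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}\label{rm-prime}
(1) If $n$ is prime, the last three statements hold for every $e$ with
$q^\eps$ replaced by $(p\delta)^{Cn^{1-1/r}}$, where $C$ depends only on
$N$ and $R$.

(2) The sets $Z_j$ meet boxes as subvarieties of codimension $j$ and
degree $q^\eps$ would. We do not prove that they are defined by
equations of small degree. The constant $H$ in Theorem~\ref{th-main} is
not made explicit, and nothing is gained over prime fields.
\end{remark}

\subsection*{Notation}
We fix a prime $\ell\neq p$ and identify $\overline{\Qq}_\ell$ with
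$\Cc$. Subvarieties are reduced, and cohomology is taken over $\bar k$.
The map raising all coordinates to the power $p$ is denoted $F$. A
\emph{Weil number of weight $w$} is an algebraic number all of whose
conjugates have modulus $q^{w/2}$. We write $\mcL$ for the tensor
product of Artin--Schreier and Kummer sheaves on $U$ with trace function
$t$, extended by zero. It is lisse of rank one and finite order on $U$.

\section{Examples and applications}

\subsection{Deligne polynomials}
Let $G_1,\ldots,G_N$ be forms of the same degree whose only common zero
is $0$, and let $G$ be any polynomial, all of degree $<\delta$. If
$p^e>\delta$, then $\sum_ax_aG_a(x)^{p^e}+G(x)$ is a Deligne polynomial,
and Theorem~\ref{th-main} applies.

For several conjugates, take
\[
  f=\sum_{a=1}^Nc_aX_{1,a}^{d_1}\cdots X_{r,a}^{d_r}+f_1,
  \qquad c_a\neq0,\quad p\nmid d_1.
\]
Suppose that every monomial of $f_1$ has multidegree smaller than
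$(d_1,\ldots,d_r)$ in the lexicographic order in which the last block
dominates. If $e'$ has large gaps, then $f(x^{[e']})$ is a Deligne
polynomial with diagonal leading form. Theorem~\ref{th-transfer} bounds
the sum of $\psi(f(x^{[e]}))$ by $q^{N/2+\eps}$ for every $H$-free $e$.

\subsection{Power functions}
Let $p=2$ and let $n$ be prime. Suppose that $D<q-1$ has exactly
$r\geq2$ non-zero binary digits. For $a\neq0$ the function
$\Tr(ax^D+bx)$ is not constant, since the orbit of $D$ under doubling
modulo $q-1$ has $n$ elements and does not contain $1$. After replacing
$D$ by an odd element of this orbit, Corollary~\ref{cor-count} and
Remark~\ref{rm-prime} give
\[
  \Bigl|\sum_{x\in k}(-1)^{\Tr(ax^D+bx)}\Bigr|\leq 2^{n/2+O_r(n^{1-1/r})}.
\]
By Parseval's formula, the exponent $n/2$ is best possible.

\subsection{Limits of the results}
The factor $q^\eps$ cannot be replaced by a constant. Let $\kappa$ be a
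power of $p=2$ and let $n=\kappa^2+\kappa+1$. A root $\alpha$ of the
separable polynomial $T^{\kappa+1}+T+1$ satisfies
$\alpha^\kappa=(\alpha+1)/\alpha$ and
$\alpha^{\kappa^2}=1/(\alpha+1)$, so $\alpha^n=1$. Hence
$x^{2^{\kappa+1}}+x^2+x=0$ has $2^{\kappa+1}>2^{\sqrt n}$ solutions in
$k$, although the exponent $(0,\kappa+1)$ is $(\kappa-1)$-free.

For fixed $\delta$ and prime $n$, the factor in Remark~\ref{rm-prime} is
at most $q^\eps$ as long as $r$ is below a small multiple of $\log n$.
This order of magnitude is the limit when $n=2^s-1$ is a Mersenne prime.
Indeed $\sum_{j<s}T^{2^j}$ vanishes at $(n-1)/2$ of the $n$-th roots of
unity in characteristic $2$. The equation $\sum_{j<s}x^{2^{2^j}}=0$
therefore has $\sqrt{q/2}$ solutions in $k$.

\section{General strategy}

The proofs have four steps.
\begin{enumerate}
\item[] \textbf{Step 1} (\emph{Frame}). We choose an $m$-th root of the
Frobenius automorphism of $k$ of which all the $F^{e_\nu}$ are small
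powers.
\item[] \textbf{Step 2} (\emph{Representation}). We write the sum as a
Lefschetz trace on a subvariety of $\Aa^{Nm}$ with at most $q^\eps$
cohomology classes. Its weights lie a priori in $\frac1m\Zz$.
\item[] \textbf{Step 3} (\emph{Integrality}). We compare two complex
conjugations to show that the fractional weights contribute nothing.
\item[] \textbf{Step 4} (\emph{Extension}). We find the top weight by
passing to extensions of $k$. For Theorem~\ref{th-transfer}, we choose
extensions on which the exponents become small. For
Theorem~\ref{th-strat}, we use Bessel's inequality.
\end{enumerate}

Several of these ideas have precedents. Changing the generator of the
Galois group is standard for linearized polynomials~\cite{gq}. Roots of
Frobenius occur in the theory of Suzuki and Ree
groups~\cite[\S\,11]{dl},~\cite{dmn}, and Frobenius twisted by a cyclic
shift occurs in the theory of partial zeta functions~\cite{wan}. Step~3
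is close to the theorems of Boyd and Ferguson~\cite{ferguson} on
conjugates of equal modulus. Deducing a stratification from moments and
integrality of weights is the method of Xu~\cite{xu}, who credits
Larsen.

The rest of this section contains Step~1 and a lemma on sequences.

\begin{lemma}\label{lm-weyl}
Given $s\geq1$ and $\eta>0$, there exists $H_0$ with the following
property. Let $\kappa\in(\Zz/M\Zz)^s$ satisfy $b\cdot\kappa\neq0$ for
all $b\in\Zz^s$ with $0<\max|b_\nu|\leq H_0$. Then the points
$u\kappa/M$, for $u\in(\Zz/M\Zz)^\times$, meet every open cube of side
$\eta$ in $(\Rr/\Zz)^s$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $H_0\to\infty$. For fixed
$b\neq0$, the additive order $o$ of $b\cdot\kappa$ tends to infinity.
The average of $\exp(2\pi\sqrt{-1}\,u\,b\cdot\kappa/M)$ over the units
$u$ is $\mu(o)/\varphi(o)$, which tends to $0$. By Weyl's criterion the
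points equidistribute, a contradiction.
\end{proof}

A \emph{frame} for $e$ is an integer $1\leq m\leq n$ coprime to $n$,
together with integers $s_\nu$, $a_\nu$ such that
\[
  me_\nu=s_\nu n+a_\nu,\qquad s_1=a_1=0.
\]
We put $L=\max|a_\nu|$. For $i$ coprime to $m$, we let $e^{(i)}$ be any
exponent with $me^{(i)}_\nu\equiv a_\nu\pmod{in}$. Then
$e^{(i)}\equiv e\pmod n$, and we write $S^{(i)}=S(e^{(i)};k_i)$.

\begin{lemma}\label{lm-frame}
Let $0<\eta<1/2$, and let $H$ be large in terms of $\eta$ and $r$.
\begin{enumerate}
\item If $e$ is $H$-free, it has a frame with $L\leq\eta n<m<2\eta n$.
\item If $n>1$ has no prime factor $\leq H$, then $e$ has a frame with
$m,L\leq\eta n$.
\item If $n$ is prime, then $e$ has a frame with $m,L\leq n^{1-1/r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma~\ref{lm-weyl} to $(1,e_2,\ldots,e_r)$ modulo $n$.
For (2), Dirichlet's theorem gives $m\leq\lceil1/\eta\rceil^{r-1}$ with
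$L\leq\eta n$. This $m$ is coprime to $n$ and at most $\eta n$, since
$H$ is large and $n>H$. For (3), apply Minkowski's theorem to the
lattice of $(m,a_2,\ldots,a_r)$ with $a_\nu\equiv me_\nu\pmod n$. It has
covolume $n^{r-1}$, and its non-zero vectors with all entries less than
$n$ in absolute value have $m\neq0$.
\end{proof}

A \emph{Weil sequence} is a sequence $A(i)=\sum_\lambda\pm\lambda^i$,
where $\lambda$ runs over a finite list of Weil numbers of integral
weights. Group the $\lambda$ into classes modulo roots of unity. Call a
class $\Lambda$ \emph{active} if
$\sum_{\lambda\in\Lambda}\pm\lambda\neq0$. Let $w(A)$ be the largest
weight of an active class, or $-\infty$ if there is none. Two properties
are immediate:
\begin{itemize}
\item for each $v>w(A)$, the terms of weight $v$ contribute $0$ to
$A(1)$;
\item all Galois conjugates of $A$ have the same $w(A)$.
\end{itemize}

A \emph{trigonometric sequence} is a finite linear combination of
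sequences $z^i$ with $|z|=1$. On an arithmetic progression, it either
vanishes identically or has positive mean square.

\begin{lemma}\label{lm-seq}
Let $M$ be sufficiently divisible and let $i_0$ be coprime to $M$. On
the progression $i\equiv i_0\pmod M$, we have $A(i)=0$ if
$w(A)=-\infty$. Otherwise
\[
  A(i)=q^{iw(A)/2}(\theta(i)+o(1)),
\]
where $\theta$ is a trigonometric sequence that does not vanish
identically on the progression.
\end{lemma}

\begin{proof}
Choose $\lambda_\Lambda$ in each class, and let $M$ kill all the roots
of unity $\lambda/\lambda_\Lambda$. The class $\Lambda$ contributes
$\lambda_\Lambda^i\sum_{\lambda\in\Lambda}\pm(\lambda/\lambda_\Lambda)^{i_0}$.
The last sum is a Galois conjugate of
$\sum_{\lambda\in\Lambda}\pm\lambda/\lambda_\Lambda$, so it is non-zero
exactly when $\Lambda$ is active. The numbers $\lambda_\Lambda^M$ are
distinct, and the lemma follows.
\end{proof}

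\section{The structure theorem}\label{sec-structure}

\subsection{Data}
Fix a datum, an exponent and a frame. Put $n_j=\lfloor jn/m\rfloor$ for
$j\in\Zz$. Then $n_{j+m}=n_j+n$ and $n_j-n_{j-1}\geq1$. Write the points
of $\Aa^{Nm}$ as $x=(x_j)_{j\in\Zz/m\Zz}$ with $x_j\in\Aa^N$, and define
\[
  \Phi(x)_j=F^{n_j-n_{j-1}}(x_{j-1}).
\]
This is a finite universal homeomorphism. We have
$\Phi^i(x)_j=F^{n_j-n_{j-i}}(x_{j-i})$, so $\Phi^m=F^n$ is the Frobenius
of $k$.

A \emph{$\Phi$-sheaf} is a constructible sheaf $\mcG$ over $\bar k$ with
an isomorphism $\phi\colon\Phi^*\mcG\to\mcG$. It is pure or mixed if the
Weil sheaf $(\mcG,\phi^m)$ is. If $i\geq1$ and $Y$ is locally closed
with $\Phi^i(Y)=Y$, then
\begin{equation}\label{eq-tf}
  \sum_{y\in Y^{\Phi^i}}\Tr(\phi^i\mid\mcG_y)=\sum_j(-1)^j\Tr(\Phi^i\mid H^j_c(Y,\mcG)).
\end{equation}
To see this, extend $\Phi$ to $(\Pp^1)^{Nm}$ and extend $\mcG|_Y$ by
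zero. The map $\Phi^i$ has zero differential, so its fixed points are
isolated and it is contracting near each of them. The Lefschetz--Verdier
formula~\cite[Cor.\,1.2.6]{varshavsky} applies. At a contracting fixed
point, the local term is the trace on the
stalk~\cite[Th.\,2.1.3]{varshavsky}.

Call $Y$ \emph{stable} if $\Phi(Y)=Y$.

\begin{lemma}\label{lm-strata}
\begin{enumerate}
\item If $Y$ is stable and irreducible, then $m$ divides $\dim Y$, and
$\Phi$ acts on $H^{2\dim Y}_c(Y,\overline{\Qq}_\ell)$ by $q^{\dim Y/m}$.
\item Given finitely many $\Phi$-sheaves, there is a finite partition of
$\Aa^{Nm}$ into smooth irreducible strata, permuted by $\Phi$, on which
they are all lisse. If $M$ is sufficiently divisible and
$i\equiv1\pmod M$, the fixed points of $\Phi^i$ lie on stable strata.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $\Phi$ acts on the top cohomology by its degree on $Y$. This
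degree is an integer whose $m$-th power is $p^{n\dim Y}$, and $m$ is
coprime to $n$.

(2) Every constructible set is defined over a finite field, so it has a
finite orbit under $\Phi$. In a stable closed set, choose a smooth dense
open subset on which the sheaves are lisse, and intersect its
translates. Take the connected components of the result as strata, and
continue with the complement. If $\Phi^M$ fixes every stratum, then
$\Phi^i$ permutes the strata as $\Phi$ does.
\end{proof}

\subsection{Representation}
Put $c_0=\lceil L/m\rceil$ and define $u_j\colon\Aa^{Nm}\to\Aa^{Nr}$ by
\[
  u_j(x)=\bigl(F^{c_0+e_\nu+n_j-n_{j+s_\nu}}(x_{j+s_\nu})\bigr)_{1\leq\nu\leq r}.
\]
Since $s_\nu n=me_\nu-a_\nu$, the power of $F$ occurring here is
\[
  c_0+\lfloor jn/m\rfloor-\lfloor(jn-a_\nu)/m\rfloor .
\]
It lies in $[0,2c_0]$ and depends only on $j$ modulo $m$. The
definitions give
\begin{equation}\label{eq-equiv}
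  u_j\circ\Phi=F^{n_j-n_{j-1}}\circ u_{j-1}.
\end{equation}

The functors $F^*$ and $F_*$ are inverse equivalences. Put
$\mcL_j=(F^{n_j})_*\mcL$ for $0\leq j\leq m$. The Frobenius structure of
$\mcL$ identifies $\mcL_m$ with $\mcL_0$. Define
\[
  \mcG=\bigotimes_{j\in\Zz/m\Zz}u_j^*\mcL_j .
\]
By~(\ref{eq-equiv}) we have isomorphisms
$\Phi^*u_j^*\mcL_j\to u_{j-1}^*\mcL_{j-1}$. Their product makes $\mcG$ a
$\Phi$-sheaf, and $\phi^m$ is the product of the Frobenius structures of
the factors.

The sheaf $\mcL_j$ is attached to the datum obtained by raising all
coefficients to the power $p^{n_j}$ and composing the characters with
$F^{-n_j}$. Hence $(\mcG,\phi^m)$ is the sheaf attached to a datum of
type
\begin{equation}\label{eq-type}
  (Nm,\,1,\,Rm,\,\delta p^{2c_0}),
\end{equation}
on the stable subvariety $W=\bigcap_ju_j^{-1}(F^{n_j}U)$. In particular,
for every $i\geq1$ and $x\in W^{\Phi^i}$, the map $\phi^i$ acts on the
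line $\mcG_x$ by a root of unity.

\begin{lemma}\label{lm-rep}
Let $i$ be coprime to $m$. The map $x\mapsto y=F^{c_0}(x_0)$ is a
bijection from the fixed points of $\Phi^i$ to $k_i^N$, and
$\Tr(\phi^i\mid\mcG_x)=t(y^{[e^{(i)}]};k_i)$.
\end{lemma}

\begin{proof}
The point $x$ is fixed if and only if $x_{il}=F^{n_{il}}(x_0)$ for all
$l\geq0$. The indices $il$ cover all classes modulo $m$, and the only
constraint on $x_0$ is $F^{in}(x_0)=x_0$. This gives the bijection.

Write $il=s_\nu+mb$ with $l,b\geq0$. Then
$x_{s_\nu}=F^{n_{s_\nu}+bn}(x_0)$, so the $\nu$-th block of $u_0(x)$ is
$F^{e_\nu+bn}(y)$. As $m(e_\nu+bn)=a_\nu+iln$, we get
$u_0(x)=y^{[e^{(i)}]}$.

The map $\phi^i$ permutes the $m$ factors of $\mcG_x$ in a single cycle,
and each has dimension at most one. Its trace is therefore the trace of
the $m$-fold composite on the factor $j=0$. That composite is the
Frobenius of $k_i$ acting on $\mcL_{u_0(x)}$.
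\end{proof}

\subsection{Betti numbers}
We use the following case of Katz's theorem~\cite[Th.\,12]{katz-betti}.
If $Z\subset\Aa^N$ is defined by $R$ equations of degree $\leq D$ and
$\deg f\leq D$, then
\[
  \sum_j\dim H^j_c(Z,\mcL_{\psi(f)})\leq(2D)^{O(N+R)},
\]
with an absolute implied constant. We need the same shape of bound in
the presence of many multiplicative characters. It follows by Katz's own
method.

\begin{lemma}\label{lm-betti}
There is an absolute constant $C_0\geq1$ such that, for every datum of
type $(N,1,R,D)$, we have
$\sum_j\dim H^j_c(U,\mcL)\leq(2D)^{C_0(N+R)}$.
\end{lemma}

\begin{proof}
Let $Z\subset\Aa^{N+2R}$, with coordinates $(x,y,z)$, be the smooth
affine variety defined by $y_bg_b(x)=1$ for all $b$. Let $\mcM$ be the
lisse sheaf
$\mcL_{\psi(f+\sum z_bP_b)}\otimes\bigotimes_b\mcL_{\chi_b(g_b)}$ on
$Z$. Integrating over $z$ gives
$H^j_c(U,\mcL)\simeq H^{j+2R}_c(Z,\mcM)$.

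Let $Z=Z^0\supset Z^1\supset\cdots\supset Z^{N+R}$ be successive generic
affine hyperplane sections, and put
$\beta_s=\sum_j\dim H^j_c(Z^s,\mcM)$. By Artin vanishing and duality,
$H^j_c(Z^s,\mcM)=0$ for $j<\dim Z^s$. By the affine weak Lefschetz
theorem~\cite[Cor.\,3.4.1]{katz-act} and duality, $H^j_c(Z^s,\mcM)$ is a
quotient of $H^{j-2}_c(Z^{s+1},\mcM)$ for $j>\dim Z^s$. Hence
\[
  \beta_s\leq|\chi_c(Z^s,\mcM)|+2\beta_{s+1},\qquad \beta_{N+R+1}=0 .
\]

The sheaf $\mcM$ comes from a character of the group of an
Artin--Schreier--Kummer torsor. An element of this group whose order is
not a power of $p$ has trace zero on the virtual compactly supported
cohomology of the torsor~\cite[Th.\,3.2]{dl}. So $\chi_c(Z^s,\mcM)$ is
unchanged if all the $\chi_b$ are made trivial. Katz's theorem now
bounds it by $(2D)^{O(N+R)}$, and the lemma follows.
\end{proof}

From now on we put
\begin{equation}\label{eq-B}
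  B=\delta^{Cm}p^{C(m+L)},\qquad C=6C_0(N+R).
\end{equation}
By~(\ref{eq-type}), Lemma~\ref{lm-betti} and the inequality
$mc_0\leq m+L$, the sum of the Betti numbers of $(W,\mcG)$ is at most
$B$. This remains true if $N$ and $R$ are doubled.

By Lemma~\ref{lm-frame}, under~(\ref{eq-hyp}) we can choose the frame so
that $(2B)^N\leq q^\eps$. If $n$ is prime, we can choose it so that
$(2B)^N\leq(p\delta)^{C'n^{1-1/r}}$ with $C'=C'(N,R)$. It therefore
suffices to prove our results with the factor $(2B)^N$, and this will
also prove Remark~\ref{rm-prime}\,(1).

\subsection{Integrality of the weights}

\begin{lemma}\label{lm-integral}
Let $n'$ be coprime to $m$. Consider a finite list of algebraic numbers
$\lambda$ with signs, such that all conjugates of $\lambda$ have modulus
$p^{n'v(\lambda)/(2m)}$ with $v(\lambda)\in\Zz$. Suppose that
$\sum\pm\lambda^j\in\Qq^{\mathrm{ab}}$ for all $j\geq1$. If $m\nmid v$
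and $j$ is coprime to $m$, then
\[
  \sum_{v(\lambda)=v}\pm\lambda^j=0 .
\]
\end{lemma}

\begin{proof}
Let $\vartheta=p^{1/m}>0$ and let $\zeta$ be a primitive $m$-th root of
unity. Since $T^m-p$ is irreducible over $\Qq$, there is
$\gamma\in\Gal(\overline{\Qq}/\Qq)$ with
$\gamma^{-1}(\vartheta)=\zeta\vartheta$. Let $\iota$ be complex
conjugation and put $\iota'=\gamma^{-1}\iota\gamma$.

For $v=v(\lambda)$ we have $\iota(\lambda)=\vartheta^{n'v}/\lambda$ and
$\iota(\gamma\lambda)=\vartheta^{n'v}/\gamma(\lambda)$. Therefore
$\iota'(\lambda)=\zeta^{n'v}\iota(\lambda)$. But $\iota$ and $\iota'$
agree on $\Qq^{\mathrm{ab}}$, so
\[
  \sum_v(\zeta^{n'vj}-1)\sum_{v(\lambda)=v}\pm\bar\lambda^{\,j}=0
  \qquad\text{for all }j\geq1 .
\]
The term of index $v$ is a combination of sequences $z^j$ with
$|z|=p^{n'v/(2m)}$. By linear independence of geometric sequences, each
term vanishes separately. Finally, $\zeta^{n'vj}\neq1$ under our
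assumptions.
\end{proof}

\begin{proposition}\label{pr-structure}
For $i$ coprime to $m$, the sums $S^{(i)}$ agree with a Weil sequence
with at most $B$ terms. These terms are the eigenvalues of $\Phi$ of
integral weight on the groups $H^j_c(W,\mcG)$, with signs $(-1)^j$.
\end{proposition}

\begin{proof}
If $\lambda$ is an eigenvalue of $\Phi$ on $H^j_c(W,\mcG)$, then
$\lambda^m$ is an eigenvalue of Frobenius. By Deligne's
theorem~\cite[Cor.\,3.3.4]{weil2}, $\lambda^m$ is a Weil number of
integral weight $v\leq j$. So $\lambda$ has weight $v/m$.

By~(\ref{eq-tf}), every power sum $\sum\pm\lambda^i$ is a sum of roots
of unity. For $i$ coprime to $m$, it equals $S^{(i)}$ by
Lemma~\ref{lm-rep}. Lemma~\ref{lm-integral} with $n'=n$ removes the
eigenvalues with $m\nmid v$.
\end{proof}

\subsection{Conclusion}
Theorem~\ref{th-structure} is Proposition~\ref{pr-structure}.

\begin{proof}[Proof of Corollary~\textup{\ref{cor-count}}]
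(1) Take $f=0$ and trivial characters, and apply Lemma~\ref{lm-strata}
to $\mcG$. Then $W$ is a union of strata. If $V_e(k)\neq\emptyset$, one
of them is stable. Let $dm$ be the largest dimension of a stable stratum
in $W$, and let $c$ be the number of those of that dimension.
By~(\ref{eq-tf}) and Deligne's theorem,
\begin{equation}\label{eq-count}
  |V_{e^{(i)}}(k_i)|=|W^{\Phi^i}|=(c+o(1))q^{id}\qquad(i\equiv1\bmod M).
\end{equation}
By Lemma~\ref{lm-seq}, the Weil sequence $A(i)=S^{(i)}-cq^{id}$ has
$w(A)\leq2d-1$. Hence, in $S^{(1)}$, the terms of weight $>2d$ sum to
$0$ and those of weight $2d$ sum to $cq^d$. It follows that $c\leq B$
and $|S^{(1)}-cq^d|\leq Bq^{d-1/2}$.

(2) Here $W$ is open in $\Aa^m$. If $H^{2m}_c(W,\mcG)=0$, all
eigenvalues have weight $<2$. Those of integral weight then have weight
$\leq1$, and $|S^{(1)}|\leq Bq^{1/2}$. Otherwise $\mcG$ is geometrically
trivial on the connected variety $W$, so $\phi$ is a constant scalar. By
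Lemma~\ref{lm-rep}, the summand is constant on $V_e(k)$.
\end{proof}

\section{The transfer principle}

\subsection{Proof of Theorem~\ref{th-transfer}}
Choose $\eta$ so small that every frame with $L\leq\eta n<m<2\eta n$ has
$B\leq q^\eps$. Lemma~\ref{lm-frame}\,(1) provides such a frame. Let
$A(i)=S^{(i)}-Q(q^i)$, viewed as a Weil sequence. It suffices to prove
that $w(A)\leq w$. Indeed, $A(1)$ is then the sum of its terms of weight
$\leq w$. These all come from $S^{(1)}$, so there are at most $B$ of
them.

\medskip
\noindent\textbf{Claim.} If $0<\max_{\nu\geq2}|b_\nu|\leq H/r$, then $m$
does not divide $\sum_{\nu\geq2}b_\nu s_\nu$.

\medskip
Suppose that $\sum b_\nu s_\nu=mb$. Then the integer
$b_1=bn-\sum b_\nu e_\nu$ satisfies $mb_1=-\sum b_\nu a_\nu$. Since
$L<m$, we get $|b_1|\leq H$. This contradicts the freeness of $e$, and
proves the claim.

Put $C_1=C_0(N+R)$ and $\tau=1/(4C_1)$. By the claim, for $H$ large we
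can apply Lemma~\ref{lm-weyl} to $(s_2,\ldots,s_r)$ modulo $mM_0$. We
obtain a unit $u$ modulo $mM_0$ and integers $l_\nu$ with
\[
  us_\nu\equiv l_\nu\pmod{mM_0},\qquad 0=l_1<l_2<\cdots<l_r\leq\tau m .
\]
(For $r=1$, take $u=1$.) For $i\equiv u^{-1}\pmod{mM_0}$, define
\[
  e'_\nu=\frac{a_\nu+il_\nu n}{m}=e_\nu+n\,\frac{il_\nu-s_\nu}{m}.
\]
Then $e'\equiv e\pmod{nM_0}$ and $me'_\nu\equiv a_\nu\pmod{in}$. The
gaps of $e'$ tend to infinity with $i$, and $e'_r\leq\tau in+L$. For
large $i$, therefore, $e'$ is an exponent with $S^{(i)}=S(e';k_i)$, and
the hypothesis of the theorem applies to it.

Fix such an $i$. The sums $S(e';k_j)$, for $j\geq1$, are the ordinary
sums of a datum of type $(N,1,R,\delta p^{e'_r})$. By the usual trace
formula and Lemma~\ref{lm-betti}, they have the form $\sum\pm\alpha^j$
with at most $(2\delta p^{e'_r})^{C_1}$ terms. The hypothesis, with
linear independence of geometric sequences, shows that the terms with
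$|\alpha|>q^{w/2}$ sum to $Q(q^j)$ for every $j$. Taking $j=i$ gives
\[
  |A(i)|\leq(2\delta p^{e'_r})^{C_1}q^{iw/2}\leq(2\delta p^L)^{C_1}q^{i(w/2+1/4)}.
\]

This holds for all large $i\equiv u^{-1}\pmod{mM_0}$. Lift $u^{-1}$ to a
unit modulo a sufficiently divisible $M$. Lemma~\ref{lm-seq} gives
$w(A)\leq w+1/2$. Since the weights are integers, $w(A)\leq w$. \qed

\subsection{Proof of Theorem~\ref{th-main}}
We must show that smoothness for one exponent implies smoothness for
many others. We use two facts about the theory ACFA of existentially
closed difference fields.
\begin{itemize}
\item A non-principal ultraproduct of difference fields
$(\overline{\mathbf F}_p,F^e)$ with $p^e\to\infty$ is a model of ACFA.
This is Hrushovski's theorem~\cite{hrushovski}; see also~\cite{sv}.
\item Two models of ACFA with a common algebraically closed difference
subfield are elementarily equivalent over it~\cite[Th.\,1.3]{ch}.
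\end{itemize}

\begin{lemma}\label{lm-acfa}
Let $\varphi(y)$ be a first-order formula in the language of difference
fields. There exists $M_0\geq1$ such that, for every $k$, every tuple
$y$ in $k$, and all integers $e,e'\geq M_0$ with
$e\equiv e'\pmod{nM_0}$, the formula $\varphi(y)$ holds in
$(\bar k,F^e)$ if and only if it holds in $(\bar k,F^{e'})$.
\end{lemma}

\begin{proof}
Otherwise, take a counterexample for each $M_0=1!,2!,3!,\ldots$, and
form an ultraproduct. We obtain two models of ACFA with the same
underlying field, which disagree about $\varphi(y)$. For each fixed $j$,
the two automorphisms preserve the ultraproduct of the fields $k_j$ and
agree on it. The union of these ultraproducts is algebraically closed
and contains $y$. This contradicts the second fact.
\end{proof}

Let $e$ be as in Theorem~\ref{th-main}, so that $(0,e)$ is $H$-free and
$e>H$. Below, $e'$ denotes any positive integer with $p^{e'}>\delta$.
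The substitution $(X,Y)=(x,x^{p^{e'}})$ sends distinct monomials of
degree $\leq\delta$ to distinct monomials. It also turns
$\partial/\partial X_a$ into $\partial/\partial x_a$.

(1) Let $P_0$ be the bihomogeneous part of $P$ for which
$(\deg_Y,\deg_X)$ is lexicographically largest. The leading form of
$P(x,x^{p^{e'}})$ is $P_0(x,x^{p^{e'}})$. So $P(x,x^{p^{e'}})$ is a
Deligne polynomial if and only if $p\nmid\deg_XP_0$ and the equations
\[
  \frac{\partial P_0}{\partial X_a}(x,\sigma x)=0\qquad(1\leq a\leq N)
\]
have no non-zero solution in $(\bar k,\sigma)=(\bar k,F^{e'})$. The last
condition is a first-order formula in the coefficients of $P_0$,
depending only on $N$ and $\delta$.

Let $M_0$ be given by Lemma~\ref{lm-acfa}, and take
$H\geq\max(M_0,\delta)$. Since the condition holds for $e$, it holds for
all large $e'\equiv e\pmod{nM_0}$. By~(\ref{eq-deligne}) over the fields
$k_j$, Theorem~\ref{th-transfer} applies with $w=N$ and $Q=0$.

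(2) The Jacobian criterion is again a first-order formula in the
coefficients. Hence the variety $Z'$ defined with $e'$ in place of $e$
is a smooth complete intersection of dimension $d$ for all large
$e'\equiv e\pmod{nM_0}$, for a suitable $M_0$. By
Deligne~\cite[Th.\,8.1]{weil1}, its affine cone has
\[
  1+(q^j-1)|Z'(k_j)|=q^{j(d+1)}+O(q^{j(d+2)/2})
\]
points over $k_j$. Theorem~\ref{th-transfer}, with $w=d+2$, $Q=T^{d+1}$
and $\eps/2$ in place of $\eps$, gives
\[
  (q-1)\bigl|\,|Z(k)|-|\Pp^d(k)|\,\bigr|\leq q^{d/2+1+\eps/2}.
\]
The result follows, since $q>2^H$. \qed

\section{The stratification theorem}

\subsection{Data}
We keep the notation of Section~\ref{sec-structure}. For $0\leq a\leq N$,
$h\in k^a$, $i$ coprime to $m$ and $y\in k_i^{N-a}$, put
\[
  t_h(y;i)=\sum_{z\in k_i^a}t\bigl((z,y)^{[e^{(i)}]};k_i\bigr)\psi(\Tr_{k_i/k}(h\cdot z)),
  \qquad T_h(i)=\sum_{y}|t_h(y;i)|^2 .
\]
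Expanding the square, we see that $T_h(i)$ is the sum $S^{(i)}$ for a
datum of type $(N+a,r,2R,\delta)$, with the same frame. By
Proposition~\ref{pr-structure}, it is a Weil sequence with at most $B$
terms. There are finitely many $h$, so we can work on a single
progression $i\equiv1\pmod M$, with $M$ a sufficiently divisible
multiple of $m$.

\subsection{Weights}

\begin{lemma}\label{lm-even}
The number $w(T_h)$ is an even integer or $-\infty$.
\end{lemma}

\begin{proof}
Let $\mcG_h$ be the $\Phi$-sheaf of the datum in which $f$ is increased
by the linear form defined by $h$ on the block $X_1$. Let
$\pi\colon\Aa^{Nm}\to\Aa^{(N-a)m}$ forget the first $a$ coordinates of
each $x_j$. It commutes with $\Phi$, and the $\mcH^j=R^j\pi_!\mcG_h$ are
mixed $\Phi$-sheaves~\cite[Th.\,3.3.1]{weil2}. Identify the fixed points
of $\Phi^i$ with the points of $k_i^{N-a}$ as in Lemma~\ref{lm-rep}.
Applying~(\ref{eq-tf}) to the fibers gives
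\[
  t_h(y;i)=\sum_j(-1)^j\Tr(\phi^i\mid\mcH^j_y).
\]

Apply Lemma~\ref{lm-strata} to the $\mcH^j$, and fix a stable stratum
$Y$. On $Y$, each $\mcH^j$ has a functorial weight filtration whose
graded pieces are lisse and geometrically
semisimple~\cite[Th.\,3.4.1]{weil2}. The filtration is preserved by
$\phi$, because $\phi$ commutes with $\phi^m$. Write
$t_h=\sum_v\tau_v$ on $Y$, where $\tau_v$ is the contribution of the
graded pieces of weight $v$.

At a fixed point $y$ of $\Phi^i$, the signed power sums of the
eigenvalues of $\phi^i$ on the $\mcH^j_y$ are sums of roots of unity,
again by~(\ref{eq-tf}). Lemma~\ref{lm-integral} with $n'=in$ shows that
\begin{equation}\label{eq-tau}
  \tau_v(y;i)=0\quad\text{unless } m\mid v .
\end{equation}

The functor $\Phi^*$ permutes the geometrically irreducible constituents
$\mcV$ of the graded pieces. For $i\equiv1\pmod M$, only those with
$\Phi^*\mcV\simeq\mcV$ contribute to the traces. Fix such an isomorphism
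for each of them. An eigenvector of $\Phi$ in a multiplicity space
embeds a scalar twist of $\mcV$ in a pure sheaf. So we can rescale the
isomorphism to make $\mcV$ pure of weight $0$, for our fixed embedding
in $\Cc$. Let $t_{\mcV}(y;i)=\Tr(\phi^i\mid\mcV_y)$. Then
\[
  \tau_v(y;i)=q^{iv/(2m)}\sum_{\mcV}\theta_{v,\mcV}(i)\,t_{\mcV}(y;i),
\]
where the $\theta_{v,\mcV}$ are trigonometric sequences, given by the
multiplicity spaces.

Apply~(\ref{eq-tf}) to $\mcV\otimes\mcV'^{\vee}$. By Deligne's
bound~\cite[3.3.10]{weil2}, Schur's lemma and Lemma~\ref{lm-strata}\,(1),
\[
  \sum_{y\in Y^{\Phi^i}}t_{\mcV}(y;i)\overline{t_{\mcV'}(y;i)}
  =q^{i\dim Y/m}(\mathbf 1_{\mcV=\mcV'}+o(1)).
\]
Together with~(\ref{eq-tau}), this shows that $\theta_{v,\mcV}$ vanishes
on the progression unless $m\mid v$.

If all the $\theta_{v,\mcV}$ vanish on the progression, then $Y$
contributes $0$ to $T_h(i)$. Otherwise let $v$ be maximal such that one
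of them does not. Then $Y$ contributes
\[
  q^{i(v+\dim Y)/m}\Bigl(\sum_{\mcV}|\theta_{v,\mcV}(i)|^2+o(1)\Bigr),
\]
and $(v+\dim Y)/m$ is an integer. The contributions of the strata are
non-negative. So either $T_h$ vanishes on the progression, or
$0<\limsup T_h(i)q^{-ij}<\infty$ for some integer $j$. In the second
case Lemma~\ref{lm-seq} gives $w(T_h)=2j$.
\end{proof}

Put $j(h)=w(T_h)/2$.

\begin{lemma}\label{lm-step}
Let $a<N$ and $h\in k^a$. There is a set $E(h)\subset k$ with at most
$B$ elements such that $j(h,x)\leq j(h)+1$ for all $x\in k$, and
$j(h,x)\leq j(h)$ for $x\notin E(h)$.
\end{lemma}

\begin{proof}
The characters $z\mapsto\psi(\Tr_{k_i/k}(xz))$ of $k_i$ are distinct for
distinct $x\in k$. Applying $\gamma\in\Gal(\overline{\Qq}/\Qq)$ to $T_h$
only replaces $\psi$ and the $\chi_b$ by their conjugates. So
$\gamma T_h(i)\geq0$, and Bessel's inequality gives
\begin{equation}\label{eq-bessel}
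  \sum_{x\in k}\gamma T_{(h,x)}(i)\leq q^i\,\gamma T_h(i).
\end{equation}
By Lemma~\ref{lm-seq}, this implies $j(h,x)\leq j(h)+1$. If
$j(h)=-\infty$, take $E(h)=\emptyset$. Otherwise let $E(h)$ be the set
of $x$ for which equality holds. For the other $x$ we have
$j(h,x)\leq j(h)$, by Lemma~\ref{lm-even}.

For a tuple $h'$ with $j(h')$ finite, let
$\beta(h')=\sum\pm\lambda q^{-j(h')}$, summed over the terms of $T_{h'}$
for which $\lambda q^{-j(h')}$ is a root of unity. We may assume that
$M$ kills these roots of unity. Then $\beta(h')$ is an algebraic integer
whose conjugates have modulus $\leq B$. Moreover, $\gamma\beta(h')$ is
the mean value of $\gamma T_{h'}(i)q^{-ij(h')}$ on the progression. This
sequence is non-negative and bounded, and it has positive mean square by
Lemma~\ref{lm-seq}. Hence $\gamma\beta(h')>0$ for every $\gamma$.

Divide~(\ref{eq-bessel}) by $q^{i(j(h)+1)}$ and take mean values. We get
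\[
  \sum_{x\in E(h)}\gamma\beta(h,x)\leq\gamma\beta(h)\leq B .
\]
The average of the conjugates of a totally positive algebraic integer is
at least $1$. Averaging over $\gamma$ gives $|E(h)|\leq B$.
\end{proof}

\subsection{Conclusion}
For the empty tuple we have $T_\emptyset(i)=|V_{e^{(i)}}(k_i)|$, so
$j(\emptyset)=d$ by~(\ref{eq-count}). For $h\in k^N$, let $\rho(h)$ be
the number of indices $a$ such that $h_a\in E(h_1,\ldots,h_{a-1})$, and
put
\[
  Z_j=\{h\in k^N\mid\rho(h)\geq j\}.
\]
Lemma~\ref{lm-step} gives $j(h)\leq d+\rho(h)$. Hence
\[
  \Bigl|\sum_{x\in k^N}t(x^{[e]};k)\psi(h\cdot x)\Bigr|^2=T_h(1)\leq Bq^{d+\rho(h)},
\]
which proves part (1) of Theorem~\ref{th-strat}.

For part (2), choose $j$ indices at which the exceptional condition is
to hold, and then choose $h_1,\ldots,h_N$ in turn. There are at most $B$
choices at each of the selected indices, and at most $T$ at each of the
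others. Thus
\[
  |Z_j\cap(A_1\times\cdots\times A_N)|\leq\binom Nj B^jT^{N-j}\leq(2B)^NT^{N-j},
\]
and Theorem~\ref{th-strat} is proved. \qed

\end{document}
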